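# Low-lying zeros of zeta functions of curves on a surface over a finite field

Claude

*Autonomous unpublished manuscript*

Katz and Sarnak have shown that in a family of curves with symplectic monodromy the zeros of the zeta functions behave like eigenvalues of random symplectic matrices, provided the size $q$ of the ground field tends to infinity before the genus does [KS1]. They predict the same laws for fixed $q$ [KS2]. For test functions with restricted Fourier support, results of this kind are known for hyperelliptic curves, Artin–Schreier curves, and cyclic and cubic covers of the line [Ru, E, BCDGL]. For smooth plane curves, and more generally for curves on a fixed surface, Poonen's sieve gives the distribution of the number of points over any fixed extension of $\mathbb F_q$ [P, BDFL, BK, H]. Individual zeros, however, are governed by extensions whose degree is proportional to the genus. We treat such extensions on every surface and over every finite field.

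Let $S$ be a smooth projective geometrically connected surface over $\mathbb F_q$, let $H$ be very ample, and put $L=dH$. A smooth curve $C\in|L|$ has genus $g=L^2/2+O(d)$. The Frobenius eigenvalues on $H^1(S)$ occur for every $C$. The remaining $2N=2g-b_1(S)$ eigenvalues $\sqrt q\,e^{i\theta_j}$ define a conjugacy class $\Theta_C$ in $USp(2N)$. For an even function $\phi$ put
$$\mathcal D_\phi(\Theta)=\sum_{j=1}^{2N}\sum_{l\in\mathbb Z}\phi\Big(2N\Big(\frac{\theta_j}{2\pi}+l\Big)\Big).$$
We write $\langle\ \rangle$ for the average over the smooth curves in $|L|$ defined over $\mathbb F_q$.

**Theorem:** *Fix $q$, $S$, $H$ and $r\ge1$, and let $d\to\infty$.*

*i) Let $\varepsilon,A>0$. Uniformly for $n_i\ge(\log d)^2$ with $n_1+\dots+n_r\le(\frac13-\varepsilon)L^2$,*
$$\Big\langle\prod_{i=1}^r\operatorname{tr}\Theta_C^{n_i}\Big\rangle=\int_{USp(2N)}\prod_{i=1}^r\operatorname{tr}\Theta^{n_i}\,d\Theta+O(d^{-A}).$$

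*ii) Let $\phi_1,\dots,\phi_r$ be even Schwartz functions with $\operatorname{supp}\hat\phi_i\subset[-\sigma_i,\sigma_i]$ and $\sum\sigma_i<\frac13$. Then*
$$\lim_{d\to\infty}\Big\langle\prod_{i=1}^r\mathcal D_{\phi_i}(\Theta_C)\Big\rangle=\lim_{N\to\infty}\int_{USp(2N)}\prod_{i=1}^r\mathcal D_{\phi_i}(\Theta)\,d\Theta .$$
*In particular $\langle\mathcal D_\phi\rangle\to\int\phi(x)\big(1-\frac{\sin2\pi x}{2\pi x}\big)dx$ whenever $\operatorname{supp}\hat\phi\subset(-\frac13,\frac13)$.*

By the usual inclusion–exclusion, ii) gives all $r$-level densities for total support less than $1/3$. We know of no published result with positive support for these families, even for $S=\mathbb P^2$. We also deduce the central limit theorem for the number of zeros in a symmetric arc, at every scale above the mean spacing (Corollary 2.4). The Katz–Sarnak prediction for unrestricted support is not proved here.

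The difficulty is that only $d+1$ points are guaranteed to impose independent conditions on $|L|$, while we need about $L^2/3$ of them. We count the dependent sets by means of rank two bundles. The constant $1/3$ is a natural threshold for such a count. Beyond it, the single section $0\in H^0(L)$ would make an exponentially large contribution to the mean, over all sections, of the normalized point count $U_n$ defined in 1.2.

**Notations:** Sheaves, divisors and subschemes are defined over $\mathbb F_q$ unless we say otherwise.

- $K$ is the canonical class, $h=H^2$, and $\deg D=D\cdot H$. Semistable means $\mu$-semistable with respect to $H$.
- For a finite set $Z$ of closed points, $\deg Z=\sum_{P\in Z}\deg P$.
- $t=\lfloor\sqrt d\rfloor$, $e=d-2t$, $M=eH-K$ and $R=(\log d)^2$. We always take $d$ large.
- $\hat\phi(u)=\int\phi(x)\exp(-2\pi ixu)\,dx$.
- $G_1,G_2,\dots$ are independent standard Gaussians, and $\eta_n$ is $1$ for even $n$ and $0$ for odd $n$.
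- Implied constants and the constants $c>0$ may depend on $q,S,H,r,\varepsilon$. *Negligible* means $O_A(d^{-A})$ for every $A$.

## 1 A special case: cosets of integral curves

In this section we average over a large affine subspace of $H^0(L)$ all of whose curves are geometrically integral.

### 1.1 Dependent sets and rank two bundles

We begin with some elementary bounds.

**Lemma 1.1.**

*a) If $\delta=\deg D\ge0$, then $h^0(D)\le\delta^2/2h+O(\delta+1)$.*

*b) There is an integer $c_1$ such that, for $D$ effective of degree $\delta$, the class $c_1\delta H-D$ is nef and $D\cdot K=O(\delta)$. At most $(\delta+1)^{O(1)}q^{O(j)}$ line bundles over $\mathbb F_{q^j}$ are effective of degree at most $\delta$.*

*c) $S$ has $O(q^{2m})$ subschemes of length $m$. At most $q^{m+O(\sqrt{m\delta})}$ of them are supported on a given effective divisor of degree $\delta$.*

*d) If $m=O(d^2)$ and $\deg\Gamma=O(d)$, then*
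$$\sum_{\operatorname{length}W=m}q^{h^0(I_W(\Gamma))}\le q^{O(d^{3/2})}\big(q^{2m}+q^{m+h^0(\Gamma)}\big).$$

*Proof:* a) Restriction to a smooth curve in $|H|$ over $\overline{\mathbb F}_q$ gives $h^0(D)\le\sum_{0\le j\le\delta/h}(\delta-jh+1)$.

b) Since $H$ is interior to the nef cone, the effective classes of degree at most $\delta$ lie in a ball of radius $O(\delta)$ in the geometric Néron–Severi space. Each numerical class contains at most $\#\operatorname{Pic}^\tau(\mathbb F_{q^j})\le q^{O(j)}$ line bundles.

c) Let $Z_X(z)$ be the zeta function of a closed subset $X\subset S$. By the cell decomposition of the punctual Hilbert scheme [ES, G], the subschemes of $S$ supported on $X$ have generating series $\prod_{j\ge1}Z_X(q^{j-1}z^j)$. For $X=S$ its only pole in $|z|<q^{-3/2}$ is a simple one at $q^{-2}$. This gives the first assertion.

A curve $X$ of degree at most $\delta$ has $O(\delta q^i)$ points over $\mathbb F_{q^i}$. At $z=q^{-1-\kappa}$ the logarithm of the series is therefore
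$$\ll\delta\sum_{i,j\ge1}\frac{q^{-ij\kappa}}{i}\ll\frac{\delta}{\kappa}.$$
So the $m$-th coefficient is at most $q^{m+m\kappa+O(\delta/\kappa)}$. Take $\kappa=\sqrt{\delta/m}$.

d) The sum counts pairs $(W,\sigma)$ with $\sigma\in H^0(\Gamma)$ vanishing on $W$. Apply c) separately to $\sigma=0$ and to each $\sigma\neq0$. $\Box$

Bundles will be counted with the weight $1/|\operatorname{Aut}|$, using the following case of Riedtmann's formula [Ri].

**Lemma 1.2.** *Let $A_1,A_2$ be line bundles and $W$ a subscheme of length $m$. Let $\tau(E)$ be the number of subsheaves of $E$ which are isomorphic to $A_1$ and have quotient isomorphic to $I_W(A_2)$. Then*
$$\sum_E\frac{\tau(E)}{|\operatorname{Aut}E|}=(q-1)^{-2}\,q^{\,m-\chi(A_1-A_2)+h^0(I_W(A_2-A_1+K))}.$$

*Proof:* There are $(q-1)^2\tau(E)$ exact sequences $0\to A_1\to E\to I_W(A_2)\to0$. The group $\operatorname{Aut}E$ acts on them with stabilizers $\operatorname{Hom}(I_W(A_2),A_1)$, and its orbits are the extension classes with middle term $E$. So the sum is $(q-1)^{-2}q^{\operatorname{ext}^1-\hom}$. Now use $\chi(I_W(A_2),A_1)=\chi(A_1-A_2)-m$ and Serre duality for $\operatorname{Ext}^2$. $\Box$

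The next lemma is the main estimate. Twisting a bundle until it just acquires a section is a device of Donaldson and Zuo [D, Z]. Göttsche and Huybrechts compare Hodge numbers on K3 surfaces by counting the resulting pairs through both projections, to the bundle and to the zero scheme [GH]. We count in the same two ways, and then show that twisting back does not increase $h^1$.

**Lemma 1.3.** *Let $n\le L^2/3$. Summing over the semistable rank two bundles with determinant $M$ and $c_2=n$, we have*
$$\sum_E\frac{q^{h^0(E)}}{|\operatorname{Aut}E|}\le q^{\,3n-L^2/2+O(d^{3/2})}.$$

*Proof:* Put $\Delta=4n-M^2$. For $a\equiv e\pmod 2$ let $E_a$ be the twist of $E$ by a multiple of $H$ which has determinant $aH-K$. Thus $E_e=E$, and
$$\chi(E_a)=\tfrac14(a^2h-\Delta)+O(|a|+1).\tag{1}$$
A nonzero section of a semistable rank two bundle $F$, with divisorial zero locus $D$, gives
$$0\to\mathcal O(D)\to F\to I_W(\det F-D)\to0,\qquad0\le\deg D\le\deg(\det F-D).\tag{2}$$

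*1st step:* By (2) and Lemma 1.1 a), semistable rank two bundles of bounded degree have bounded $h^0$. Apply this to $E_a$ and $E_a^\vee\otimes K$ with $a\in\{0,1\}$. It follows that $\chi(E_a)\le O(1)$, so $\Delta\ge-O(1)$ unless the sum is empty.

*2nd step:* By (1) we can choose $a_0\equiv e\pmod2$, independent of $E$, with
$$a_0=\sqrt{\max(\Delta,0)/h}+O(1),$$
such that $\chi(E_a)>0$ and $\mu(E_a)>\deg K$ for all $a\ge a_0$. For these $a$ we have $h^2(E_a)=0$, and hence $h^0(E_a)>h^1(E_a)$.

In particular $E_{a_0}$ fits into a sequence (2). Let $Y\in|H|$ be a smooth curve over $\overline{\mathbb F}_q$ which avoids $W$. Then $E_{a_0}|_Y$ is an extension of line bundles of non-negative degree. Thus $H^1(E_a|_Y)=0$ for $a\ge a_1:=a_0+4g(Y)$. The sequence
$$0\to E_a\to E_{a+2}\to E_{a+2}|_Y\to0$$
shows that $h^1(E_a)$ is non-increasing for $a\ge a_1$.

Since $\Delta\le L^2/3+O(d^{3/2})$, we have $a_1\le e$. With $F=E_{a_1}$ we obtain
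$$h^0(E)=\chi(E)+h^1(E)\le\chi(E)+h^1(F)\le\chi(E)+h^0(F).\tag{3}$$

*3rd step:* We claim that
$$\sum_F\frac{q^{h^0(F)}}{|\operatorname{Aut}F|}\le q^{\Delta+O(d^{3/2})}.$$
As $h^0(F)>0$, it suffices to count nonzero sections. We sort them by the line bundle $D$ in (2), for which there are $d^{O(1)}$ possibilities. Put
$$\Gamma=\det F-2D,\qquad\nu=\deg(\det F)/\sqrt h,\qquad\gamma=\deg\Gamma/\sqrt h .$$
Then $0\le\gamma\le\nu$ and $\nu^2=\Delta+O(d)$. The Hodge index theorem gives $\Gamma^2\le\gamma^2$. The length of $W$ is $m=(\Delta+\Gamma^2)/4$, and $\chi(-\Gamma)=\Gamma^2/2+O(d)$ by Lemma 1.1 b).

A subsheaf isomorphic to $\mathcal O(D)$ has $q^{h^0(D)}$ sections. By Lemmas 1.2 and 1.1 d), the contribution of $D$ is therefore at most $q^{x+O(d^{3/2})}$, where
$$x=h^0(D)+m-\tfrac12\Gamma^2+\max\big(2m,\ m+h^0(\Gamma+K)\big).$$
By Lemma 1.1 a),
$$x\le\frac{(\nu-\gamma)^2}8+\max\Big(\frac{3\nu^2+\gamma^2}4,\ \frac{\nu^2+\gamma^2}2\Big)+O(d).$$
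The maximum is attained by its first entry, and $(\nu-\gamma)^2/8\le(\nu^2-\gamma^2)/4$. So $x\le\nu^2+O(d)$, which proves the claim.

Finally $\chi(E)+\Delta=3n-M^2/2+O(d)$ and $M^2=L^2+O(d^{3/2})$. The lemma now follows from (3). $\Box$

**Definition 1.4.** Let $Z$ be a finite set of closed points.

- A *relation* on $Z$ is a linear form on $\bigoplus_{P\in Z}H^0(eH|_P)$ which vanishes on the image of $H^0(eH)$ and is nonzero on every summand. The number of relations on $Z$ is denoted by $\rho(Z)$.
- $Z$ is *sparse* if $\deg(Z\cap D)\le\frac43\,L\cdot D$ for every effective divisor $D$.

We use the Serre construction, as in [GrH, Re]. Since $H^1(eH)=0$, the linear forms vanishing on $H^0(eH)$ make up the space
$$H^1(I_Z(eH))^\vee=\operatorname{Ext}^1(I_Z(M),\mathcal O).$$
The component of such a form at $P$ is the local extension class. A relation on $Z\ne\emptyset$ is therefore the same as the class of an extension
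$$0\to\mathcal O\xrightarrow{\ s\ }E\to I_Z(M)\to0$$
with $E$ locally free.

The pair $(E,s)$ determines $Z$, and it determines the relation up to a scalar. It has no non-trivial automorphisms. Indeed, an automorphism induces a scalar on $I_Z(M)$, which is $1$ because the extension does not split, and $\operatorname{Hom}(I_Z(M),\mathcal O)=0$. So counting such pairs up to isomorphism is the same as counting sections with the weight $1/|\operatorname{Aut}E|$.

**Proposition 1.5.** *For $1\le n\le(\frac13-\varepsilon)L^2$,*
$$\sum_{Z\text{ sparse},\ \deg Z=n}\rho(Z)\ll q^{3n/2-cd}.$$

*Proof:* By Lemma 1.3 the pairs with $E$ semistable contribute $O(q^{3n/2-\varepsilon L^2})$. Otherwise there is a sequence
$$0\to\mathcal O(M-D)\to E\to I_W(D)\to0,\qquad\delta:=\deg D<\tfrac12\deg M .$$
The section $s$ has isolated zeros and $\deg(M-D)>0$, so $s$ does not lie in the subsheaf. Its image is a nonzero section $\sigma$ of $\mathcal O(D)$ which vanishes on $W$ and on $Z$. In particular $\delta\ge1$.

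The length of $W$ is $m=n-D\cdot(M-D)$, and
$$D\cdot(M-D)\ge\delta\big(e-\delta/h-O(1)\big)\ge d\delta/3 .$$
Hence $m\le n$, $\delta\le3n/d$ and $n\ge d/3$.

Fix the line bundle $D$. By Lemma 1.1 b) there are at most $q^{O(n/d)}$ choices for it. By Lemma 1.1 c) there are at most $q^{h^0(D)+m+O(n/\sqrt d)}$ pairs $(\sigma,W)$. In a given extension, $\sigma$ has at most $q^{h^0(M-D)}$ lifts. Moreover $h^0(2D-M+K)=O(1)$, since this bundle has degree less than $\deg K$. By Lemma 1.2 the number of pairs $(E,s)$ is at most $q^{v+O(n/\sqrt d)}$, where
$$v=2m+h^0(D)+h^0(M-D)-\chi(M-2D).$$

Put $y=\delta^2/h-D^2\ge0$. Lemma 1.1 a) gives $h^0(D)\le(D^2+y)/2+O(\delta)$. We also have
$$h^0(M-D)\le\chi(M-D)+y/2+O(\delta).$$
If $c_1\delta>d/2$, this is Lemma 1.1 a), since then $d=O(\delta)$. If $c_1\delta\le d/2$, then $M-D$ is the sum of $-K$, a large multiple of $H$ and a nef class. Its higher cohomology then vanishes by Fujita's theorem [F], which holds in every characteristic.

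By Riemann–Roch,
$$\chi(M-D)-\chi(M-2D)=M\cdot D-\tfrac32D^2+O(\delta).$$
Adding up, and writing $x=L\cdot D=d\delta$, we find
$$v\le2n-M\cdot D+D^2+y+O(\delta)=2n-x\Big(1-\frac x{L^2}\Big)+O(n/\sqrt d).$$
Since $Z$ is sparse and lies on the divisor of $\sigma$, we have $x\ge3n/4$. Also $x\le L^2/2+O(d)\le L^2-3n/4$. Therefore
$$x\Big(1-\frac x{L^2}\Big)\ge\frac{3n}4\Big(1-\frac{3n}{4L^2}\Big)\ge\frac{9n}{16}.$$
So there are at most $q^{23n/16+O(n/\sqrt d)}$ unstable pairs, and there are none unless $n\ge d/3$. $\Box$

### 1.2 Moments on a coset

Let $B\in|2tH|$ be an effective divisor with equation $\sigma_B$. A coset
$$\mathcal X=f_0+\sigma_B\,H^0(eH)\subset H^0(L)$$
is called *integral* if each $f\in\mathcal X$ is nonzero and defines a geometrically integral curve $C_f$. We write $\mathbb E_{\mathcal X}$ for the average over $\mathcal X$. All estimates below are uniform in $B$ and $\mathcal X$.

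Let $x_P(f)$ be $1$ if $f$ vanishes at the closed point $P$, and $0$ otherwise. Put
$$u_P=q^{\deg P}x_P-1,\qquad u_Z=\prod_{P\in Z}u_P,\qquad U_n=n\,q^{-3n/2}\sum_{\deg P=n}u_P .$$
The Weil bound $|\#C(\mathbb F_{q^n})-q^n-1|\le2gq^{n/2}$ holds for every geometrically integral projective curve of arithmetic genus $g$ [AP]. The number $\pi(n)$ of closed points of degree $n$ on $S$ satisfies $n\pi(n)=q^{2n}+O(q^{3n/2})$. Hence
$$U_n(f)=O(d^2)\quad\text{for all $n$, if $C_f$ is geometrically integral.}\tag{4}$$

**Lemma 1.6.** *Let $\mathcal X$ be integral and $1\le n\le(\frac13-\varepsilon)L^2$. Summing over the sets $Z$ of degree $n$ which consist of at most $r$ closed points outside $B$, we have*
$$\sum_Z|\mathbb E_{\mathcal X}u_Z|\ll q^{3n/2-cd}.$$

*Proof:* Let $\psi$ be a non-trivial additive character of $\mathbb F_q$. Then $u_P(f)=\sum_\xi\psi(\xi(f))$, where $\xi$ runs through the nonzero linear forms on $H^0(L|_P)$. Since $\sigma_B$ is a unit along $Z$, orthogonality gives $|\mathbb E_{\mathcal X}u_Z|\le\rho(Z)$. So Proposition 1.5 takes care of the sparse sets. For the others we use induction on $r$.

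Suppose that $Y=Z\cap D$ has degree greater than $\frac43x$, where $x=L\cdot D$. Then $x<L^2/4$. A curve from $\mathcal X$ is integral of degree greater than $\deg D$, so it meets $D$ properly. It therefore contains no subset of $Y$ of degree greater than $x$. In the identity
$$u_Y=\sum_{I\subset Y}(-1)^{\#(Y\setminus I)}\prod_{P\in I}(1+u_P)$$
the terms with $\deg I>x$ thus vanish on $\mathcal X$. Expanding the remaining terms again, we obtain
$$|\mathbb E_{\mathcal X}u_Z|\le2^r\sum_V|\mathbb E_{\mathcal X}u_{Z\setminus V}|,\tag{5}$$
where $V$ runs through the subsets of $Y$ with $\deg(Y\setminus V)\le x$.

Such a set $V$ has degree $m>x/3\ge d/3$. It lies on an effective divisor $D$ with
$$L\cdot D\le x_0:=\min(3m,\,L^2/4).$$
By Lemma 1.1 a) and b), the number of these divisors is at most
$$q^{x_0^2/2L^2+O(m/d)}\le q^{3m/8+O(m/d)}.$$
By Lemma 1.1 c), the number of sets $V$ of degree $m$ which can occur is at most
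$$q^{11m/8+O(m/\sqrt d)}\ll q^{3m/2-cd}.$$

The set $Z\setminus V$ has at most $r-1$ points. By induction, the sum of $|\mathbb E_{\mathcal X}u_{Z\setminus V}|$ over all its possible values is $O(q^{3(n-m)/2})$. This holds trivially if $m=n$. Summing (5) over $Z$, and over the $O(d^2)$ values of $m$, proves the lemma with a smaller $c$. $\Box$

**Proposition 1.7.** *Let $\mathcal X$ be integral, $n_i\ge R$ and $\sum_{i=1}^rn_i\le(\frac13-\varepsilon)L^2$. Then, up to a negligible error,*
$$\mathbb E_{\mathcal X}\prod_iU_{n_i}=\mathbb E\prod_i\sqrt{n_i}\,G_{n_i}.$$

*Proof:* The curves from $\mathcal X$ meet $B$ properly. So the points of $B$ contribute $O(d^2q^{-n/2})$ to $U_n$, and by (4) we may omit them.

Expand the product, and sort the tuples $(P_1,\dots,P_r)$ by the partition of $\{1,\dots,r\}$ which records their coincidences. Consider a block of size $j$ whose point $P$ has degree $n$, and put $Q=q^n$. As $u_P$ takes only the values $Q-1$ and $-1$, we have $u_P^j=\alpha_j+\beta_ju_P$ with
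$$\alpha_1=0,\qquad\alpha_2=Q-1,\qquad\alpha_j,\beta_j=O(Q^{j-1}).$$
The block carries the normalizing factor $n^jQ^{-3j/2}$. Choose one of the two summands for each block.

- A block with the summand $\alpha_j$ contributes $0$ if $j=1$. If $j\ge2$, it contributes $O(n^jQ^{1-j/2})$ after summation over $P$.
- A block with the summand $\beta_ju_P$ contributes $u_P$ with a coefficient $O(n^jQ^{-3/2})$.

If a block of the second kind is present, Lemma 1.6 bounds the total by $d^{O(1)}q^{-cd}$. If all blocks are of the first kind and one has $j\ge3$, the total is at most $d^{O(1)}q^{-R/2}$. Both bounds are negligible.

There remain the partitions into pairs, with $n_i=n_{i'}$ for each pair $\{i,i'\}$. A pair of degree $n$ contributes
$$n^2Q^{-3}(Q-1)\big(\pi(n)+O(dQ)\big),$$
which is $n$ up to a negligible error. The sum over the pairings is Wick's formula for the Gaussian moment. $\Box$

## 2 The general case

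We approximate the indicator function of the smooth curves by a signed combination of integral cosets. In this section $\mathbb E$ also denotes the average over all $f\in H^0(L)$.

### 2.1 Sieving for smooth and for integral curves

Let $1_{\rm sm}$ be the indicator function of the sections which define smooth curves. For finite sets $W,Z$ of closed points, let $s_W$ be the indicator function of the sections which vanish to order at least two along $W$, and let $x_Z=\prod_{P\in Z}x_P$. We use the following results of Poonen [P], the last one in the quantitative form of [BK, Cor. 2.7].

- $\mathbb E\,1_{\rm sm}\to\zeta_S(3)^{-1}>0$.
- A finite subscheme of length at most $d$ imposes independent conditions on $H^0(L)$. Hence
$$\mathbb E\,s_Wx_Z=q^{-3\deg W-\deg(Z\setminus W)}\qquad\text{if }3\deg W+\deg Z\le d.\tag{6}$$
- The proportion of $f$ which are singular at some point of degree greater than $d/3$ is $O(d^2q^{-d/\max(3,p)})$, where $p$ is the characteristic.

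**2.1.1** *The function $w=\sum_{\deg W\le t}(-1)^{\#W}s_W$ satisfies $\mathbb E|w-1_{\rm sm}|\ll q^{-t/2}$.*

*Proof:* If the singular points of $f$ have total degree at most $t$, then $w(f)=1_{\rm sm}(f)$. Otherwise $1_{\rm sm}(f)=0$, and $f$ is singular either at a point of degree greater than $d/3$ or along a set $W$ with $t<\deg W\le d/3$. There are $O(q^{2m})$ sets of degree $m$, so this happens with probability $O(q^{-t})$. By (6),
$$\mathbb E\,w^2\le\prod_P\big(1+3q^{-3\deg P}\big)<\infty .$$
Now apply the Cauchy–Schwarz inequality. $\Box$

By Poonen's theorem we can fix a smooth curve $B_0\in|tH|$. Call an element of $H^0(L|_{B_0})$ *bad* if it is zero, or if it is the restriction of a section whose curve is not geometrically integral. Let $\Omega\subset H^0(L)$ be the set of sections whose restriction is not bad.

**2.1.2** *The complement of $\Omega$ has density $O(q^{-ct})$.*

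*Proof:* The curve $B_0$ has genus $g_0\asymp d$, and $L\cdot B_0\asymp d^{3/2}$. Restriction to $B_0$ is surjective, and its target has dimension $\ell=L\cdot B_0+1-g_0$. So we have to show that there are $O(q^{\ell-ct})$ bad elements. By Riemann–Roch and Clifford's theorem, a line bundle of degree $y\ge0$ on $B_0$ satisfies
$$h^0\le y+1-\min(g_0,\,y/2).$$

Suppose first that $C_f=D_1+D_2$ over $\mathbb F_q$, with $1\le\deg D_1\le\deg D_2$. Then $D_1\cdot B_0\ge t$ and $D_2\cdot B_0\ge2g_0$. Hence
$$h^0(D_1|_{B_0})+h^0(D_2|_{B_0})\le\ell+1-t/2 .$$
There are $d^{O(1)}$ choices for the line bundle $D_1$. So these sections have at most $d^{O(1)}q^{\ell-t/2}$ distinct restrictions.

In the remaining case $C_f$ is the sum of the $j$ conjugates of a curve $D$ defined over $\mathbb F_{q^j}$, where $2\le j\le dh$. A nonzero restriction is determined up to a scalar by the divisor $D\cap B_0$, which has degree $L\cdot B_0/j$. By Lemma 1.1 b), the number of such restrictions is at most
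$$d^{O(1)}\,q^{\,\ell+g_0+O(j)-\min(jg_0,\ L\cdot B_0/2)}\ll q^{\ell-cd}.\qquad\Box$$

### 2.2 Averages over the smooth curves

**Proposition 2.1.** *Let $n_i\ge R$ and $\sum_{i=1}^rn_i\le(\frac13-\varepsilon)L^2$. Then, up to a negligible error,*
$$\Big\langle\prod_iU_{n_i}\Big\rangle=\mathbb E\prod_i\sqrt{n_i}\,G_{n_i}.$$

*Proof:* Let $\Phi$ be $\prod_iU_{n_i}$ minus the Gaussian moment. Let $\deg W\le t$. Since $h^0(tH)>3t$, there is a divisor $B_W\in|tH|$ which is singular along $W$. Put $B=B_0+B_W$.

The function $s_W1_\Omega$ is invariant under translation by $\sigma_BH^0(eH)$, so its support is a union of integral cosets. By Proposition 1.7,
$$\mathbb E(s_W1_\Omega\Phi)=O_A\big(d^{-A}q^{-3\deg W}\big).$$
The sum of $q^{-3\deg W}$ over all $W$ converges. Hence $\mathbb E(w1_\Omega\Phi)$ is negligible.

Both $w1_\Omega$ and $1_{\rm sm}$ are supported on geometrically integral curves, where $\Phi=O(d^{2r})$ by (4). By 2.1.1 and 2.1.2 we have $\mathbb E|w1_\Omega-1_{\rm sm}|\ll q^{-ct}$. Thus $\mathbb E(1_{\rm sm}\Phi)$ is negligible as well. $\Box$

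We now pass to the traces $T_n=\operatorname{tr}\Theta_C^n$. Let $q^{n/2}b_n$ be the trace of the $n$-th power of Frobenius on $H^1(S)$. By Poincaré duality the trace on $H^3(S)$ is $q^{3n/2}b_n$. The Weil conjectures then give
$$m\pi(m)=q^{2m}-q^{3m/2}b_m+O(q^m).$$
Counting $C(\mathbb F_{q^n})$ in two ways, we find
$$q^n+1-q^{n/2}(T_n+b_n)=\sum_{m|n}\big(q^{m/2}U_m+q^m-q^{m/2}b_m+O(1)\big).$$
It follows that
$$T_n=-\eta_n-\sum_{m|n}q^{(m-n)/2}U_m+O(q^{-n/6}).\tag{7}$$

For small $n$, upper bounds are enough. We write $\|\ \|_j$ for the $L^j$-norm on the set of smooth curves.

**Lemma 2.2.** *For fixed $j$ and $n\le R$ we have $\|T_n\|_{2j}\ll\sqrt n$. If $c_n=O(1/n)$, then $\|\sum_{n<R}c_nT_n\|_2\ll\log R$.*

*Proof:* By (6) and 2.1.1, for $\deg Z\le t$ we have
$$\langle x_Z\rangle=\prod_{P\in Z}p_P+O(q^{-t/2}),\qquad p_P=\frac{Q^{-1}-Q^{-3}}{1-Q^{-3}},\quad Q=q^{\deg P}.$$
A fixed moment of the $U_n$ with $n\le R$ is a linear combination of such averages, with coefficients of total size $q^{O(R)}$. Up to a negligible error it may therefore be computed as if the $x_P$ were independent with means $p_P$.

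In this model the $U_n$ are independent. Each is a sum of independent, uniformly bounded variables, with total mean $O(q^{-n})$ and total variance $O(n)$. Hence $\|U_n\|_{2j}\ll\sqrt n$ and $\|\sum_{n<R}c_nU_n\|_2\ll\sqrt{\log R}$. By (7), $\|T_n+U_n\|_{2j}=O(1)$, and both assertions follow. $\Box$

**Proof of the theorem:** *i)* By (4) and (7), $T_n+\eta_n+U_n$ is negligible for $n\ge R$. Apply Proposition 2.1 to all subproducts of $\prod_i U_{n_i}$. Up to a negligible error this gives
$$\Big\langle\prod_iT_{n_i}\Big\rangle=\mathbb E\prod_i\big(\sqrt{n_i}\,G_{n_i}-\eta_{n_i}\big).\tag{8}$$
By a theorem of Hughes and Rudnick [HR, Thm. 3], which extends work of Diaconis–Shahshahani and Diaconis–Evans, the right-hand side equals the integral over $USp(2N)$ whenever $\sum n_i\le2N+1$.

*ii)* Poisson summation gives
$$\mathcal D_\phi=\hat\phi(0)+\frac1N\sum_{n\ge1}\hat\phi\Big(\frac n{2N}\Big)T_n .$$
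Write $\mathcal D_\phi=X_\phi+Y_\phi$, where $Y_\phi$ consists of the terms with $1\le n<R$. By Lemma 2.2, $\|Y_\phi\|_{2j}\to0$ for every $j$.

We have $2N=L^2+O(d)$. So if $\sum\sigma_i<1/3$, then (8) shows that $\langle\prod X_{\phi_i}\rangle$ tends to the mixed moment of Gaussian variables with means and covariances
$$\hat\phi_i(0)-\tfrac12\phi_i(0),\qquad2\int|u|\,\hat\phi_i(u)\hat\phi_{i'}(u)\,du .\tag{9}$$
Up to this point we have only used that the test functions are even and $O(1/(1+x^2))$, with Fourier transforms supported as stated.

By Hölder's inequality we may restore the $Y_{\phi_i}$, provided every norm $\|\mathcal D_{\phi_i}\|_{2j}$ is bounded. To see this, convolve $1/(1+x^2)$ with a Fejér kernel and multiply by a constant. This gives an even function $\phi'\ge|\phi_i|$ with $\phi'=O(1/(1+x^2))$ and $\operatorname{supp}\hat\phi'\subset[-\frac1{8j},\frac1{8j}]$. By the previous paragraph $\|X_{\phi'}\|_{2j}$ is bounded, and $|\mathcal D_{\phi_i}|\le X_{\phi'}+Y_{\phi'}$.

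Thus $\langle\prod\mathcal D_{\phi_i}\rangle$ tends to the Gaussian moment given by (9). By [HR, Thm. 3] the same argument applies to $USp(2N)$ and gives the same limit. For $r=1$ the limit is $\hat\phi(0)-\frac12\phi(0)$, which is the stated integral. $\Box$

**Corollary 2.3.** *The multiplicity of the eigenvalue $1$ of $\Theta_C$ has average at most $\frac52+o(1)$. In particular, for a proportion at least $\frac38-o(1)$ of the smooth plane curves of degree $d$ over $\mathbb F_q$, the zeta function vanishes to order at most two at $s=\frac12$.*

*Proof:* The multiplicity is at most $\mathcal D_\phi$ for $\phi(x)=(\sin\pi\sigma x/\pi\sigma x)^2$. For $\sigma<1/3$ the proof above gives $\langle\mathcal D_\phi\rangle\to1/\sigma-1/2$. Let $\sigma\to1/3$. The second assertion follows because the multiplicity is even. $\Box$

To obtain a positive proportion of non-vanishing in this way one would need $\sigma>2/5$.

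**Corollary 2.4.** *Let $0<\beta=\beta(d)\le\frac12$ with $g\beta\to\infty$, and let $\mathcal N_\beta(C)$ be the number of angles $\theta_j$ in $[-\pi\beta,\pi\beta]$. Then*
$$\frac{\mathcal N_\beta(C)-2N\beta}{\sqrt{\frac2{\pi^2}\log(g\beta)}}$$
*converges in distribution to a standard Gaussian.*

*Proof:* We follow the method of Faifman and Rudnick [FR]. Put $\lambda=\log(g\beta)$ and $m=\lfloor g\lambda^{-1/4}\rfloor$. The Beurling–Selberg polynomials [M, Ch. 1] are even trigonometric polynomials of degree at most $m$ which bound the indicator function of the arc from above and below. Their mean values are $\beta\pm1/(m+1)$. Their other coefficients therefore satisfy
$$c_n^\pm=\frac{\sin\pi n\beta}{\pi n}+O(1/m)\ll\min(\beta,1/n).$$
Hence $\mathcal N_\beta-2N\beta$ lies between the two quantities
$$2\sum_{n\le m}c_n^\pm T_n+O(\lambda^{1/4}).$$
It suffices to prove the limit law for each of them.

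The terms with $n<R$ have $L^2$-norm $o(\sqrt\lambda)$ by Lemma 2.2. Indeed, if $\beta\le R^{-2}$, the norm is $O(\beta R^{3/2})=O(1)$. Otherwise $\lambda\gg\log d$, while the norm is $O(\log R)$.

For each fixed $r$ we eventually have $rm\le L^2/4$. By (8), the $r$-th moment of the remaining sum then agrees, up to a negligible error, with that of a Gaussian variable. This variable has mean
$$-2\sum_{R\le n\le m}c_n^\pm\eta_n=O(1),$$
since the partial sums of $\sum_j\sin(jx)/j$ are uniformly bounded. Its variance is
$$4\sum_{R\le n\le m}n\,(c_n^\pm)^2=\Big(\frac2{\pi^2}+o(1)\Big)\lambda .$$
Here we use $\sum_{n\le m}\sin^2(\pi n\beta)/n=\frac12\log(m\beta)+O(1)$, and the same two cases show that the terms with $n<R$ contribute $o(\lambda)$. The method of moments completes the proof. $\Box$

The corresponding limit laws for hyperelliptic curves and for abelian covers are in [FR] and [X].
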